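\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\opp}{opp}

\title{Rank Rigidity for Injective Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{injective metric space, Helly group, quadric group, rank rigidity, polar space}
\subjclass[2020]{20F65, 20F67, 51E24}

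\begin{document}

\begin{abstract}
We prove rank rigidity for groups acting properly and coboundedly on injective metric spaces, and hence for all Helly groups and all quadric groups. Such a group, if infinite, has a strongly contracting element, is quasi-isometric to a product, or has a thick irreducible compact spherical building at infinity.

When this building has rank at least three, we show that the group acts geometrically on a symmetric space or a Bruhat--Tits building.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A flat torus theorem finds flats in a nonpositively curved space from abelian groups of isometries. Rank rigidity describes the spaces in which flats are everywhere. By work of Ballmann \cite{Ba} and Burns and Spatzier \cite{BSp2}, the universal cover of a closed nonpositively curved manifold has a periodic geodesic of rank one, is a product, or is a symmetric space of higher rank. Caprace and Sageev proved an analog for $\CAT(0)$ cube complexes \cite{CS}. Recent preprints of Cavallucci, Lytchak and Stadler treat proper $\CAT(0)$ spaces with a geometric action \cite{CLS1,CLS2}. Without geodesic completeness, their conclusion is that there is a periodic rank one line or the Tits boundary is a join or a building.

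Many groups of combinatorial nonpositive curvature are studied through a different geometry. A metric space is \emph{injective} if it is geodesic and every family of pairwise intersecting closed balls has a common point. Helly groups act properly and coboundedly on injective spaces. They include quadric groups, cocompactly cubulated groups and finitely presented C(4)-T(4) groups \cite{CCGHO}, as well as Garside groups and Artin groups of type FC \cite{HO}. Hierarchically hyperbolic groups also have such actions \cite{HHP}, so these groups need not be $\CAT(0)$. For quadric groups, Hoda and Munro proved a flat torus theorem \cite{HM}. Dru\c{t}u, Spriano and Zbinden proved \emph{weak} rank rigidity for a class of groups containing all of the above: there is a Morse element or the divergence is linear \cite{DSZ}. This leaves open the structure of the groups of linear divergence.

We determine that structure.

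\begin{mainthm}[The Injective Rank Rigidity Theorem]\label{thm:A}
Let an infinite group $G$ act properly and coboundedly on an injective metric space $E$. Then one of the following holds.
\begin{enumerate}
\item $G$ has a strongly contracting element.
\item $G$ is quasi-isometric to a product of two unbounded metric spaces.
\item A minimal closed invariant set of horofunctions of an orbit has, as a $G$-equivariant quotient, a polar space of rank $n\ge 2$. The associated spherical building $\Delta$ is compact, infinite, thick and irreducible, of type $C_n$ or $D_n$.
\end{enumerate}
\end{mainthm}

An action is \emph{proper} if, for each ball $B$, only finitely many translates $gB$ meet $B$. An element $g$ is \emph{strongly contracting} if $j\mapsto g^jo$ is a quasi-isometric embedding and balls disjoint from its image have uniformly bounded nearest point projections to the image. In case (1), $G$ is virtually cyclic or acylindrically hyperbolic \cite{SZ}. Case (3) is the higher rank case, that of uniform lattices in Euclidean buildings of type $\widetilde C_n$, which are virtually Helly \cite{CCGHO}. We do not assume that $E$ is proper, finite dimensional or geodesically complete.

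In rank at least three the building determines a model space.

\begin{mainthm}\label{thm:B}
Suppose that (1) and (2) of Theorem~\ref{thm:A} fail and that $n\geq 3$. Then $G$ acts properly and cocompactly on an irreducible symmetric space of noncompact type, or on a locally finite Bruhat--Tits building, whose building at infinity is $\Delta$.
\end{mainthm}

For $n=2$ the building $\Delta$ is a generalized quadrangle. We do not construct a model space in this case, which is also left aside in \cite{CLS2}. The Quadric Flat Torus Theorem shows that it is the only case of (3) that can arise for quadric groups.

\begin{mainthm}\label{thm:C}
Let an infinite group $G$ act properly and cocompactly on a quadric complex. Then $G$ has a Morse element, is quasi-isometric to a product of two unbounded spaces, or has a thick compact generalized quadrangle at infinity in the sense of Theorem~\ref{thm:A}.
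\end{mainthm}

No $\CAT(1)$ Tits metric is available here, so we cannot use Lytchak's rigidity theorem for spherical buildings and joins \cite{Ly}, on which the $\CAT(0)$ proofs rely. We use instead a single relation: two horofunctions are \emph{collinear} if their sum is unbounded below. We show that this relation satisfies the one-or-all axiom of Buekenhout and Shult \cite{BSh}. The main step is Theorem~\ref{thm:dichotomy}, which is proved by a packing argument.

Several ideas are borrowed from $\CAT(0)$ geometry. The central element in Proposition~\ref{prop:split} is found as in work of Ruane \cite{Ru}. Comparing the whole boundary with one top-dimensional flat goes back to Guralnik and Swenson \cite{GS}. The packing argument was suggested by the treatment of generic parallel sets in \cite[Section~4]{CLS2}, and our deduction of Theorem~\ref{thm:B} follows \cite[Section~7]{CLS2}. Proposition~\ref{prop:closing} is a closing lemma in the spirit of \cite{DSZ}, for which we give a direct proof.

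\subsection{Structure of the paper}
Section~\ref{sec:horo} contains the basic facts about horofunctions, and Section~\ref{sec:split} gives a criterion for a product decomposition. In Section~\ref{sec:frames} we introduce frames, which play the role of flats. In Section~\ref{sec:contract} we construct contracting elements and prove a general position lemma. Section~\ref{sec:block} is devoted to Theorem~\ref{thm:dichotomy}. We obtain the polar space in Section~\ref{sec:polar} and prove Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C} in Section~\ref{sec:main}.

\section{Horofunctions}\label{sec:horo}

Let $G$ and $E$ be as in Theorem~\ref{thm:A}. Fix $o\in E$, let $X=Go$, and choose $\delta>0$ so that every point of $E$ is within $\delta$ of $X$. Balls in $X$ are finite, and $G$ is finitely generated and quasi-isometric to $X$. By injectivity:
\begin{equation}\label{eq:inj}
\text{if $d(y_j,y_k)\le r_j+r_k$ for all $j,k$, then some $x\in X$ has $d(x,y_j)\le r_j+\delta$ for all $j$.}
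\end{equation}

We identify $y\in X$ with the function $d(\cdot,y)-d(o,y)$ on $X$. Let $\Xb$ be the closure of $X$ under pointwise convergence. It is a compact metrizable space of $1$-Lipschitz functions vanishing at $o$, and $G$ acts on it by $(g\xi)(x)=\xi(g^{-1}x)-\xi(g^{-1}o)$. The elements of $\partial X=\Xb\setminus X$ are the \emph{horofunctions}. Applying \eqref{eq:inj} to $o$ and $y$, with radii $R$ and $d(o,y)-R$, shows that limits of divergent sequences in $X$ are unbounded below. So $\partial X$ is closed and consists of the elements of $\Xb$ that are unbounded below.

\begin{lem}\label{lem:helly}
Let $(h_j)$ be a family of functions of the form $\xi+c$, with $\xi\in\Xb$ and $c\in\R$, such that $\inf(h_j+h_k)\le0$ for all $j,k$. Suppose that the family is finite or contains a function $d(\cdot,y)-r$. Then some $x\in X$ has $h_j(x)\le\delta$ for all $j$.
\end{lem}

\begin{proof}
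A finite family can be enlarged by $d(\cdot,o)-r$ for large $r$, so assume that the family contains $d(\cdot,y)-r$. The ball $B$ of radius $r+\delta+1$ about $y$ is finite. It therefore suffices, given a finite subfamily containing this function and $0<\epsilon<\frac12$, to find $x\in B$ at which its members are at most $\delta+3\epsilon$.

Choose $x_{jk}$ with $(h_j+h_k)(x_{jk})\le\epsilon$. Choose $d(\cdot,y_j)-r_j$ within $\epsilon$ of $h_j$ on $B$ and at all the $x_{jk}$, letting $d(\cdot,y)-r$ approximate itself. Then $d(y_j,y_k)\le r_j+r_k+3\epsilon$. Apply \eqref{eq:inj} with radii $r_j+2\epsilon$.
\end{proof}

\begin{defn}
The \emph{Gromov product} of $\xi,\eta\in\Xb$ at $x\in X$ is
\[(\xi|\eta)_x=\tfrac12\bigl((\xi+\eta)(x)-\inf(\xi+\eta)\bigr)\in[0,\infty].\]
We call $\xi$ and $\eta$ \emph{collinear}, and write $\xi\perp\eta$, if it is infinite. Otherwise they are \emph{opposite}. We write $\xi\preceq\eta$ if $\xi-\eta$ is bounded above.
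\end{defn}

The Gromov product is $G$-invariant, and
\begin{align}
2(\xi|\eta)_y&=2(\xi|\eta)_x+(\xi+\eta)(y)-(\xi+\eta)(x),\label{eq:base}\\
2(\xi|y)_x&=\xi(x)-\xi(y)+d(x,y)\qquad\text{for } y\in X.\label{eq:point}
\end{align}
Thus a bound on $(\xi|y)_x$ says that $\xi$ increases at nearly unit speed from $x$ to $y$. Points of $X$ are opposite to everything, and each horofunction is collinear with itself. If $\xi\preceq\eta$ and $\eta\perp\zeta$, then $\xi\perp\zeta$.

\begin{lem}\label{lem:cont}
If $\xi_i\to\xi$ and $\eta_i\to\eta$, then
\[(\xi|\eta)_x\le\liminf(\xi_i|\eta_i)_x\le\limsup(\xi_i|\eta_i)_x\le(\xi|\eta)_x+\delta.\]
\end{lem}

\begin{proof}
The first inequality holds because the product is a supremum of continuous functions. For the last, suppose that $(\xi_i|\eta_i)_x>t\geq 0$ for infinitely many $i$. Apply Lemma~\ref{lem:helly} to $\xi_i-\xi_i(x)+t$, $\eta_i-\eta_i(x)+t$ and $d(\cdot,x)-t$. The resulting points lie in a finite ball, so one point serves for infinitely many $i$. Evaluating $\xi+\eta$ there gives $(\xi|\eta)_x\ge t-\delta$.
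\end{proof}

We use the following consequences freely. Collinearity is a closed relation. The product $(\cdot|\cdot)_o$ is bounded on a neighborhood of any compact set of opposite pairs. If every point of a compact set $Z$ is opposite to some point of a set $P$, then there is a constant $C$ such that every $z\in Z$ has $(z|p)_o\le C$ for some $p\in P$.

\begin{lem}\label{lem:dyn}
\begin{enumerate}
\item If $\xi_i\to\xi$, if $y_i\to\eta$ with $y_i\in X$, and if $(\xi_i|o)_{y_i}$ is bounded, then $\xi\preceq\eta$.
\item Let $g_io\to\alpha$ and $g_i^{-1}o\to\beta$. If $\xi_i$ converges to a point opposite to $\beta$, then every accumulation point $\eta$ of $g_i\xi_i$ satisfies $\eta\preceq\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), we have $\xi_i(x)\le \xi_i(y_i)+d(x,y_i)\le d(x,y_i)-d(o,y_i)+C$ by \eqref{eq:point}. Part (2) follows since $(g_i\xi_i|o)_{g_io}=(\xi_i|g_i^{-1}o)_o$.
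\end{proof}

\section{Splittings}\label{sec:split}

\begin{prop}\label{prop:split}
Suppose that a finite index subgroup $H$ of $G$ preserves nonempty closed sets $A,A'\subset\partial X$, possibly equal, with $A\perp A'$. Then $G$ is virtually cyclic or quasi-isometric to a product of two unbounded spaces.
\end{prop}

\begin{proof}
Let $N$ be the set of horofunctions collinear with all of $A$, and let $N'$ be the set of those collinear with all of $N$. Both are nonempty, closed and $H$-invariant. A horofunction collinear with all of $N\cup N'$ lies in $N\cap N'$.

\emph{Case 1: $N\cap N'=\emptyset$.} Every $\xi\in\Xb$ is opposite to a point of $N\cup N'$. Since $H$ has finitely many orbits in $X$, there is $C$ such that for all $\xi\in\Xb$ and $x\in X$, some $p\in N\cup N'$ has $(p|\xi)_x\le C$. Define unbounded pseudometrics $d_N(x,y)=\sup_{p\in N}|p(x)-p(y)|$ and likewise $d_{N'}$. Taking $\xi=y$ gives $d-2C\le\max(d_N,d_{N'})\le d$.

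It remains to show that the diagonal is coarsely dense in $(X,d_N)\times(X,d_{N'})$. Given $x_1,x_2\in X$, apply Lemma~\ref{lem:helly} to the functions $p-p(x_1)$ for $p\in N$, the functions $p-p(x_2)$ for $p\in N'$, and $d(\cdot,x_1)-d(x_1,x_2)$. We obtain $x$ with $p(x)\le p(x_1)+\delta$ for all $p\in N$. For $p\in N$ there is $q\in N\cup N'$ with $(p|q)_{x_1}\le C$, and necessarily $q\in N$. Hence $p(x)\ge p(x_1)-2C-\delta$. So $d_N(x,x_1)\le2C+\delta$, and similarly $d_{N'}(x,x_2)\le 2C+\delta$.

\emph{Case 2: $S=N\cap N'\ne\emptyset$.} The points of $S$ are pairwise collinear. Put
\[A_i(x)=\{z\in X: d(x,z)\le i+\delta\text{ and }p(z)\le p(x)-i+\delta\text{ for all }p\in S\}.\]
By Lemma~\ref{lem:helly}, this finite set is nonempty. Adding the function $d(\cdot,z)-d(x,x')-\delta$, for $z\in A_i(x)$, to the family defining $A_i(x')$ shows that $A_i(x)$ and $A_i(x')$ are at Hausdorff distance at most $d(x,x')+2\delta$.

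By \cite[Propositions~3.1 and~3.7]{La}, to each function $f\colon E\to\R$ with $f(y)+f(y')\ge d(y,y')$ one can assign a point $c\in E$ with $d(c,\cdot)\le f$, in a way that is isometry-equivariant and $1$-Lipschitz for the supremum norm. Apply this to $f=\max_{z\in A_i(o)}d(\cdot,z)$ and choose $x_i\in X$ within $\delta$ of the result. Then $p(x_i)\le-i+2\delta$ for $p\in S$, and $d(x_i,hx_i)\le d(o,ho)+4\delta$ for $h\in H$.

Pass to a subsequence with $x_i=k_iy$ for some $y\in X$ and $k_i\in H$. By properness, we may assume that $k_i^{-1}sk_i$ is independent of $i$ for each $s$ in a finite generating set of $H$. Then $t=k_ik_j^{-1}$ is central in $H$. Taking $i$ much larger than $j$, we have $p(tx_j)\le p(x_j)-1$ for all $p\in S$. Fix $p\in S$. The function $F(h)=p(hx_j)$ is Lipschitz on $H$, and $F(th)=F(ht)\le F(h)-1$ because $S$ is invariant. So $t$ has infinite order. Choosing in each coset of $\langle t\rangle$ the element with least nonnegative value of $F$ gives a Lipschitz section $\sigma\colon H/\langle t\rangle\to H$. Then $(a,k)\mapsto t^k\sigma(a)$ is a bi-Lipschitz bijection $H/\langle t\rangle\times\Z\to H$.
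\end{proof}

\begin{conv}\label{conv}
Until Section~\ref{sec:proofs}, we assume that $G$ is neither virtually cyclic nor quasi-isometric to a product of two unbounded spaces. We fix a minimal nonempty closed invariant set $M\subset\partial X$.
\end{conv}

By Proposition~\ref{prop:split}, no horofunction is collinear with all of $M$. So there is a constant $C_0$ such that
\begin{equation}\label{eq:ext}
\text{for all $\xi\in\Xb$ and $x\in X$, some $p\in M$ has $(p|\xi)_x\le C_0$.}
\end{equation}
In particular, $M$ determines the metric up to a bounded error:
\[d(x,y)-2C_0\le\max_{p\in M}\bigl(p(x)-p(y)\bigr)\le d(x,y).\]

\begin{lem}\label{lem:comp}
If $\eta\in\Xb$ is opposite to $\xi\in\partial X$, then $\eta$ is opposite to some $p\in M$ with $p\preceq\xi$. In particular, for every $\xi\in\partial X$ there is $p\in M$ with $p\preceq \xi$.
\end{lem}

\begin{proof}
Take $w_i\to\eta$ and $y_i\to\xi$ in $X$, and a bound $(w_i|y_i)_o\le K$. Choose $p_i\in M$ with $(p_i|w_i)_{y_i}\le C_0$. Then
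\[p_i(w_i)-p_i(y_i)\ge d(o,w_i)+d(o,y_i)-2K-2C_0,\]
so $(p_i|w_i)_o$ and $(p_i|o)_{y_i}$ are at most $K+C_0$. Let $p$ be an accumulation point of the $p_i$, and apply Lemmas~\ref{lem:cont} and~\ref{lem:dyn}(1).
\end{proof}

\section{Flags and Frames}\label{sec:frames}

\begin{defn}
For $A\subset\partial X$, let $A^\perp=\{p\in M:p\perp A\}$ and $\spn A=A^{\perp\perp}$. A set is \emph{singular} if its points are pairwise collinear. A \emph{subspace} is a set $\spn A$ with $A\subset M$ nonempty and singular. A \emph{hyperplane} is a set $r^\perp$ with $r\in M$. We say that $r$ \emph{avoids} $Z\subset M$ if $Z\cap r^\perp=\emptyset$. We write $p\sim q$ if $p^\perp=q^\perp$.
\end{defn}

Subspaces are closed and singular. A nonempty intersection of a subspace with a hyperplane is a subspace.

\begin{defn}
A \emph{flag} of length $k$ is a sequence of opposite pairs $(p_1,q_1),\dots,(p_k,q_k)$ in $M$ such that the $p_j$ are pairwise collinear and $q_j\perp p_l$ for $l<j$. It is a \emph{frame} of size $k$ if any two of its points from different pairs are collinear. We regard a frame as a set $\cF$ of $2k$ \emph{vertices} and write $-v$ for the vertex opposite to $v$.

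The \emph{length} of a subspace $S$ is the greatest length of a flag with all $p_j\in S$. Equivalently, it is the greatest number of terms in a strictly increasing chain of subspaces of $S$.
\end{defn}

\subsection{Limits}
A \emph{limit} of a closed set $Z\subset M$ is a Hausdorff limit of translates of $Z$. To take limits \emph{along} a sequence $x_i\in X$, we choose $g_i$ with $g_ix_i=o$ and pass to a subsequence on which $g_i\xi\to\xi'$ and $g_iZ\to Z'$ for the finitely many points $\xi$ and closed sets $Z$ under discussion. Then $\xi'$ and $\eta'$ are opposite if $(\xi|\eta)_{x_i}$ is bounded, and collinear if $(\xi|\eta)_{x_i}\to\infty$. In particular, collinear points have collinear limits.

\begin{lem}\label{lem:straighten}
Every flag has a limit that is a frame. The lengths of flags are bounded.
\end{lem}

\begin{proof}
Let $m_j=\inf(p_j+q_j)$ and $w_j=(k-j+1)i$. For large $i$, the functions $p_j+w_j$ and $q_j-m_j-w_j$ satisfy the hypothesis of Lemma~\ref{lem:helly}. Let $x_i$ be the resulting point. Then $(p_j|q_j)_{x_i}\le\delta$, and $p_j(x_i)$ and $q_j(x_i)$ are within $\delta$ of $-w_j$ and $m_j+w_j$. So $(q_j+q_l)(x_i)\to\infty$ for all $j,l$, and $(p_j+q_l)(x_i)\to\infty$ for $l<j$. Hence the limit along $x_i$ is a frame with $(v|{-v})_o\le\delta$ for every vertex $v$.

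Choose one vertex from each pair of this frame. By Lemma~\ref{lem:helly}, there is a point of the ball $B(o,3\delta+1)$ at which all chosen vertices are at most $-\delta-1$. Different choices give different points, since $(v|{-v})_o\le\delta$. Thus $2^k\le|B(o,3\delta+1)|$.
\end{proof}

Let $n$ be the greatest length of a flag. A frame of size $n$ is a \emph{top frame}. A point $p\in M$ is \emph{extreme} if $\spn p$ has length one, so that all points of $\spn p$ are equivalent to $p$. The extreme points form a nonempty invariant set and so are dense in $M$.

\begin{lem}\label{lem:free}
Let $\cF$ be a top frame.
\begin{enumerate}
\item $\cF^\perp=\emptyset$. If $I\subset\cF$ is nonempty and singular, then $\spn I$ has length $|I|$ and $\spn I=(\cF\setminus-I)^\perp$.
\item For every subspace $S$ there is a singular $J\subset\cF$, with $|J|$ at most the length of $S$, such that $S\cap J^\perp=\emptyset$.
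\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $I\subset\cF$ be singular, possibly empty, and let $p\in(\cF\setminus-I)^\perp$. Any flag in $\spn{I,p}$ can be continued by the $n-|I|$ pairs of $\cF$ that miss $I$. So $\spn{I,p}$ has length at most $|I|$. For $I=\emptyset$ this is absurd. Otherwise $\spn I$ has length at least $|I|$, so it has length $|I|$ and contains $p$. The inclusion $\spn I\subset(\cF\setminus-I)^\perp$ is clear.

(2) Order the vertices as $u_1,\dots,u_n,-u_n,\dots,-u_1$. Let $J$ be the set of vertices $u$ for which some point of $S$ is opposite to $u$ and collinear with all earlier vertices. Then $S\cap J^\perp=\emptyset$ by (1). Witnesses for the elements of $J$, taken in reverse order, form a flag in $S$. This bounds $|J|$.

Suppose that $u_j$ and $-u_j$ lie in $J$, with witnesses $p$ and $p^*$. By (1), $p^*$ lies in $\spn{u_1,\dots,u_j}$. It is opposite to $-u_j$, so by length $\spn{u_1,\dots,u_{j-1},p^*}=\spn{u_1,\dots,u_j}$. As $p$ is collinear with $u_1,\dots,u_{j-1}$ and $p^*$, it is collinear with $u_j$. This is a contradiction, so $J$ is singular.
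\end{proof}

\begin{lem}\label{lem:maxframe}
Consider a property of $m$-element singular sets that passes to limits having $m$ elements, and suppose that it holds for the points $p_j$ of some flag of length $m$. Then some frame has a singular subset $I$ with the property. If $\cF$ has the greatest size among such frames, then $\cF^\perp=\emptyset$. Consequently $\spn{-I}\cap I^\perp=\emptyset$ and $\spn I\cap(-I)^\perp=\emptyset$.
\end{lem}

\begin{proof}
Such frames exist by Lemma~\ref{lem:straighten}. A point of $\cF^\perp$ could be put in front of $\cF$ to form a longer flag, and a limit of this flag would be a larger such frame. The last two intersections are contained in $\cF^\perp$.
\end{proof}

\subsection{Straight sequences}
Let $S$ be a subspace. By Lemma~\ref{lem:helly}, there are $x_i\in X$ with
\[d(o,x_i)\le i+\delta,\qquad p(x_i)\le-i+\delta\ \text{ for } p\in S,\qquad r(x_i)\le\delta\ \text{ for } r\in S^\perp.\]
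We call $(x_i)$ a \emph{straight sequence toward $S$}.

\begin{lem}\label{lem:straight}
Let $(x_i)$ be a straight sequence toward $S$, and take limits along it. Let $Z\subset M$ be closed, with $Z\cap S^\perp=\emptyset$.
\begin{enumerate}
\item If $p_i\in M$ and $p_i(x_i)\to-\infty$, then all accumulation points of the $p_i$ lie in $S$.
\item $(p|\xi)_{x_i}\le(p|\xi)_o+\delta$ for all $p\in S$ and $\xi\in\Xb$.
\item If $S=\spn I$ for a subset $I$ of a frame $\cF$, then $\cF'$ is a frame.
\item $(z|x_i)_o$ is bounded uniformly in $z\in Z$ and $i$.
\item If $\eta\in M$ avoids $S$, then $Z'\subset\spn{\eta'}$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), $(p_i|r)_o\to\infty$ for each $r\in S^\perp$. Part (2) follows from \eqref{eq:base}. So does (3), since the vertices outside $\pm I$ lie in $S^\perp$. For (4), each $z\in Z$ has $(z|p)_o\le C$ for some $p\in S$, and so $z(x_i)\ge i-\delta-2C$.

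For (5), let $\beta=\lim g_io$. By (4) and Lemma~\ref{lem:dyn}(1), we have $z'\preceq\beta$ for all $z'\in Z'$. It suffices to show that $\beta\preceq\eta'$. Choose $K$ bounding $(\cdot|\eta)_o$ on a neighborhood of $S$. Fix $y\in X$ and put $y_i=g_i^{-1}y$, so that $d(x_i,y_i)=d(o,y)$. By \eqref{eq:ext}, there are $p_i\in M$ with $p_i(y_i)\le-d(o,y_i)+2C_0$. By (1), $(p_i|\eta)_o\le K$ for large $i$. Hence $\eta(y_i)\ge d(o,y_i)-2C_0-2K$, and
\[(g_i\eta)(y)=\eta(y_i)-\eta(x_i)\ge d(o,y_i)-d(o,x_i)-2C_0-2K.\]
In the limit, $\eta'(y)\ge\beta(y)-2C_0-2K$.
\end{proof}

\section{Contracting Elements and General Position}\label{sec:contract}

Note that
\begin{equation}\label{eq:extreme}
\text{if $p$ is extreme and $\xi\in\Xb$ satisfies $\xi\preceq p$, then $\xi^\perp=p^\perp$.}
\end{equation}
Indeed, $\xi$ is a horofunction, so there is $z\in M$ with $z\preceq\xi$. Then $p^\perp\subset\xi^\perp\subset z^\perp$, and $z\sim p$.

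\begin{lem}\label{lem:contraction}
Let $p$ and $q$ be extreme. There are $g_i\in G$ with $g_io\to\alpha\preceq p$ and $g_i^{-1}o\to\beta\preceq q$. If $q$ avoids a closed set $Z$, then $g_iZ$ eventually lies in any given neighborhood of $\spn p$.
\end{lem}

\begin{proof}
Choose $a_i,b_i\in G$ with $a_io\to p$, $b_io\to q$, $a_i^{-1}o\to\omega$ and $b_i^{-1}o\to\omega^*$. Take $z,z^*\in M$ with $z\preceq\omega$ and $z^*\preceq\omega^*$. By \eqref{eq:ext} and minimality, some $hz^*$ is opposite to $z$, and then $h\omega^*$ is opposite to $\omega$. By Lemma~\ref{lem:dyn}(2), a subsequence of $g_i=a_ihb_i^{-1}$ has the first property. The second follows from \eqref{eq:extreme} and Lemma~\ref{lem:dyn}(2).
\end{proof}

\begin{prop}\label{prop:closing}
If $\{p,q\}^\perp=\emptyset$ for some $p,q\in M$, then $G$ has a strongly contracting element.
\end{prop}

\begin{proof}
The hypothesis is open in $(p,q)$, so assume that $p$ and $q$ are extreme. If $\xi\preceq p$ and $\xi^*\preceq q$, then no $\eta\in\Xb$ is collinear with both $\xi$ and $\xi^*$. Otherwise a point $z\preceq\eta$ of $M$ would lie in $\{p,q\}^\perp$, by \eqref{eq:extreme}. In particular, $\xi$ and $\xi^*$ are opposite.

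Take $g_i$ as in Lemma~\ref{lem:contraction}. There are $K$ and $K^*$ such that, for $g=g_i$ with $i$ large and all $y,z\in E$:
\begin{enumerate}
\item[(a)] $(y|go)_o\le K$ or $(y|g^{-1}o)_o\le K$;
\item[(b)] if $(y|o)_{go}\le K$ and $(z|o)_{g^{-1}o}\le K$, then $(y|z)_o\le K^*$.
\end{enumerate}
Indeed, up to changing constants we may take $y,z\in X$. If (a) failed for every $K$, a limit would be collinear with $\alpha$ and $\beta$. If (b) failed for a given $K$ and every $K^*$, then Lemma~\ref{lem:dyn}(1) would give collinear $\xi\preceq\alpha$ and $\xi^*\preceq\beta$.

Fix such a $g$ with $\lambda=d(o,go)-2K>0$. Put $x_j=g^jo$ and $O=\{x_j\}$. For $y\in E$, let $f(j)=d(y,x_j)$. By (a), $\max\{f(j-1),f(j+1)\}\ge f(j)+\lambda$ for all $j$. Since $f\geq 0$, it attains a minimum at some $j(y)$, and it increases by at least $\lambda$ at each step away from $j(y)$, except possibly the first. Taking $y=o$ shows that $j\mapsto x_j$ is a quasi-isometric embedding.

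Suppose that $j(y)-j(z)\ge4$ and let $j=j(z)+2$. Then $(y|x_j)_{x_{j+1}}\le K$ and $(z|x_j)_{x_{j-1}}\le K$. By (b), $(y|z)_{x_j}\le K^*$, so
\[d(y,z)\ge d(y,O)+d(z,O)+\lambda\bigl(|j(y)-j(z)|-3\bigr)-2K^*.\]
Thus $|j(y)-j(z)|$ is uniformly bounded whenever $d(y,z)\le d(y,O)$.
\end{proof}

For $r\in M$, let $\opp(r)=M\setminus r^\perp$.

\begin{lem}\label{lem:gp}
Every finite subset of $M$ is avoided by some point. Every set $\opp(r)$ is dense in $M$.
\end{lem}

\begin{proof}
Consider the graph on $M$ whose edges are the opposite pairs. Its components are open, hence finite in number and closed. Distinct components are collinear. By Proposition~\ref{prop:split} and Convention~\ref{conv}, the graph is connected. Let $R_k$ be the relation of being joined by a walk of length $k$. We first show that $R_2=M\times M$.

Suppose not. Then $R_3\not\subset R_2$, since otherwise $R_1\subset R_3\subset R_2$ and, by induction, $R_k\subset R_2$ for all $k\geq1$. So there is a walk $x,\omega,a,z$ with $\opp(z)\subset x^\perp$. We may take $\omega$ extreme.

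Call a nonempty finite intersection of sets $\opp(r)$ \emph{basic}. A basic set $O$ is a neighborhood of $\spn p$ for each extreme $p\in O$. So, by Lemma~\ref{lem:contraction}, any two points with a common opposite can be translated together into $O$. Choose $g$ with $gx,ga\in O$. Then $O\cap\opp(gz)$ is basic and collinear with the point $gx$ of $O$.

Suppose that $p_1,\dots,p_j$ are the points of a flag and that $O\subset\{p_1,\dots,p_j\}^\perp$ is basic. If $O\not\subset\spn{p_1,\dots,p_j}$, shrink $O$ to a basic set that misses this subspace. The previous paragraph then gives a further point $p_{j+1}\in O$ of the flag, and a smaller basic set collinear with it. Since flags have bounded length, some basic set $O$ is singular. Choose one with $\spn O$ minimal.

If $u$ and $u^*$ each have an opposite in $O$, then $O\cap\opp(u)$ spans $\spn O$ and so contains an opposite of $u^*$. Translating pairs into $O$, we conclude that $R_2$-related points are collinear and that $R_4\subset R_2$. So $R_2$ is an equivalence relation whose classes are open and singular. They are finite in number and closed, contrary to Proposition~\ref{prop:split}. Thus $R_2=M\times M$.

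We now induct on the size of a finite set $\{p_1,\dots,p_j\}$. Take an extreme $q$ avoiding $\{p_1,\dots,p_{j-1}\}$, any extreme $p$, and $g_i$ as in Lemma~\ref{lem:contraction}, with $g_ip_j\to p^*$. If $r$ is opposite to $p$ and $p^*$, then $g_i^{-1}r$ avoids $\{p_1,\dots,p_j\}$ for large $i$. Finally, if a hyperplane had interior, finitely many of its translates would cover $M$, which we have just excluded.
\end{proof}

\section{Blocking Sets}\label{sec:block}

\begin{defn}
A closed set $Z\subset M$ is \emph{$l$-blocking} if it meets every intersection of $l$ hyperplanes, and \emph{blocking} if it is $1$-blocking. A nonempty closed singular set $K\subset M$ is \emph{small} if $K^\perp$ meets every blocking set.
\end{defn}

Both properties pass to translates and to Hausdorff limits. A closed set fails to be blocking exactly when some point avoids it. Points are small, and $K$ is small if and only if $\spn K$ is. In a polar space the small subspaces are the points, and all other subspaces are blocking.

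\begin{thm}\label{thm:dichotomy}
Every subspace is either small or blocking, and no subspace is both.
\end{thm}

We need one lemma.

\begin{lem}\label{lem:full}
There are a point $\xi\in M$ and a subspace $B$ such that $\xi$ avoids $B$ and every small set containing $\xi$ is disjoint from $B^\perp$.
\end{lem}

\begin{proof}
Let $m$ be the greatest length of a small subspace. Let $\cF$ be a largest frame having a small subset $I$ with $|I|=m$. By Lemma~\ref{lem:maxframe}, $\spn{-I}$ misses $I^\perp$ and so is not blocking. Let $\eta$ avoid it, and take limits along a straight sequence toward $\spn{-I}$. Then $\cF'$ is again a largest such frame. Put $\xi=\eta'$ and $B=\spn{-I'}$.

By Lemma~\ref{lem:straight}(5), $I'\subset\spn\xi$. So $B\cap\xi^\perp\subset B\cap I'^\perp=\emptyset$. If $K$ is small and contains $\xi$, then $\spn K$ is a small subspace containing $I'$. By the choice of $m$ it equals $\spn{I'}$, which misses $B^\perp$.
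\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
It suffices to show that no set is both small and blocking. Indeed, suppose that a subspace $S$ is neither. Then some $\eta$ avoids $S$, and some blocking set $Z$ misses $S^\perp$. By Lemma~\ref{lem:straight}(5), the blocking set $Z'$ lies in $\spn{\eta'}$, so it is small.

Assume then that small blocking sets exist. We construct arbitrarily many configurations that are uniformly separated at a single base point, contradicting compactness.

\medskip
\emph{Step 1: a minimal family.} By Zorn's lemma, there is a minimal nonempty closed invariant family $\cU$ of small blocking sets that is closed under passing to small supersets. For $Z\in\cU$, the small sets containing a limit of $Z$ form such a family. So every member of $\cU$ contains a limit of every other. It follows that the largest $l$ for which a member is $l$-blocking is the same for all members. This $l\geq 1$ is finite, since every point has an opposite and members are compact.

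The span of a member is a member, so choose a subspace $T\in\cU$. Choose $r_0,\dots,r_l\in M$, with $r_0$ extreme, such that $T\cap\{r_0,\dots,r_l\}^\perp=\emptyset$. Let $K=T\cap\{r_1,\dots,r_l\}^\perp$. This set is nonempty and $r_0$ avoids it.

Take $\xi$ and $B$ from Lemma~\ref{lem:full}. The set $V$ of points that have the two properties of $\xi$ is open, by compactness of the family of small sets. It contains $\spn p$ for each extreme $p\in V$. By Lemma~\ref{lem:contraction}, after translating $T$ and the $r_j$ we may assume that $K\subset V$. Then
\[T\cap B^\perp=\emptyset,\qquad\text{and every point of $K$ avoids $B$.}\]
Choose open sets $W\supset K$ and $W^*\supset B$ and a constant $C_1$ with $(\cdot|\cdot)_o\le C_1$ on $W\times W^*$.

\medskip
\emph{Step 2: constants.} Let $(z_m)$ be a straight sequence toward $B$, and let $b_mz_m=o$. Pass to a subsequence with $b_mT\to T^-\in\cU$. By Lemma~\ref{lem:straight}(4), there is $C_2$ with
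\begin{equation}\label{eq:C2}
(p|z_m)_o\le C_2\qquad\text{for all $p\in T$ and all $m$.}
\end{equation}

Consider the set of $\beta\in\Xb$ for which some $Z\in\cU$ has $(p|\beta)_o\le\delta$ for all $p\in Z$. It is compact. Such a $Z$ contains a limit of $T^-$, so some translate of $T^-$ consists of points opposite to $\beta$. Hence there are a finite set $F\subset G$ and a constant $C_3$ such that, for each such $\beta$, some $h\in F$ has
\begin{equation}\label{eq:C3}
(p|\beta)_o\le C_3\qquad\text{for all } p\in hT^-.
\end{equation}
Put $C_4=C_3+\max_{h\in F}d(o,ho)$ and $C_5=C_2+C_4+1$.

\medskip
\emph{Step 3: the construction.} We find $g_1,g_2,\ldots\in G$ and open sets $\cN_1\supset\cN_2\supset\cdots$ of $M$, with $g_sT\subset\cN_s$, that have the following properties. Here $x_s=g_so$ and $\rho_s=g_sr_1$.
\begin{enumerate}
\item[(i)] $(p|o)_{x_s}<C_5$ for all $p\in\cN_s$.
\item[(ii)] $\cN_s$ misses $g_s\{r_0,\dots,r_l\}^\perp$, and $\cN_s\cap g_s\{r_1,\dots,r_l\}^\perp\subset g_sW$.
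\item[(iii)] $\rho_t\in g_sW^*$ for $t<s$.
\end{enumerate}
Conditions (i) and (ii) hold on a small neighborhood of $g_sT$ as soon as (i) holds on $g_sT$. Start with $g_1=1$, and suppose that $g_s$ and $\cN_s$ have been chosen.

Let $(y_i)$ be a straight sequence toward $g_sT$, and let $a_iy_i=o$. Then $(p|a_io)_o\le\delta$ for all $p\in a_ig_sT$. Choose $h_i\in F$ satisfying \eqref{eq:C3} for $\beta=a_io$, and put $k_i=a_i^{-1}h_i$. Then $(p|o)_{y_i}\le C_3$ for all $p\in k_iT^-$. By Lemma~\ref{lem:straight}(1), $k_iT^-\subset\cN_s$ for large $i$. Fix such a $k=k_i$. We have $(p|o)_{ko}\le C_4$ on $kT^-$.

We claim that $g_{s+1}=g=kb_m$ works for large $m$. Note that $gz_m=ko$ and $gT\to kT^-$. So $gT\subset\cN_s$ for large $m$. By \eqref{eq:C2}, every $p\in gT$ satisfies
\begin{equation}\label{eq:descend}
p(go)\le p(ko)-d(ko,go)+2C_2.
\end{equation}
For large $m$ it also satisfies $p(ko)<-d(o,ko)+2C_4+2$. Adding these inequalities gives (i) on $gT$.

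For (iii), let $t\le s$. The set $kT^-$ is $l$-blocking, so it contains a point $p$ of $g_t\{r_0,r_2,\dots,r_l\}^\perp$. By (ii) for $t$, this point is opposite to $\rho_t$. Choose $p_m\in kb_mT$ converging to $p$. Then $(p_m|\rho_t)_{ko}$ is bounded for large $m$, so \eqref{eq:descend} gives $\rho_t(go)-\rho_t(ko)\to\infty$ as $m\to\infty$. This says that $(g^{-1}\rho_t)(z_m)\to-\infty$. By Lemma~\ref{lem:straight}(1), $g^{-1}\rho_t\in W^*$ for large $m$. This proves the claim.

\medskip
\emph{Step 4: packing.} Fix $N$. The set $g_NT$ is $l$-blocking and lies in $\cN_s$ for all $s\le N$. Choose $p_s\in g_NT\cap g_s\{r_1,\dots,r_l\}^\perp$. By (ii) and (iii),
\[p_s\perp\rho_s,\qquad (p_s|\rho_t)_{x_s}\le C_1\quad\text{for } t<s.\]
By (i), for large $R$ we can apply Lemma~\ref{lem:helly} to the functions $p+R$, for $p\in g_NT$, and $d(\cdot,x_s)-R+d(o,x_s)-2C_5$, for $s\le N$. The resulting point $x$ satisfies
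\[p_s(x)-p_s(x_s)+d(x,x_s)\le2C_5+2\delta.\]
By \eqref{eq:base}, $(p_s|\rho_t)_x\le C$ for all $t<s\le N$, where $C=C_1+C_5+\delta$ does not depend on $N$.

On the other hand, the set of collinear pairs in $M\times M$ is compact. By Lemma~\ref{lem:cont}, it is covered by finitely many open products $U\times U^*$ on which $(\cdot|\cdot)_o>C$. Translate $x$ to $o$. If $N$ exceeds the number of these products, two pairs $(p_t,\rho_t)$ and $(p_s,\rho_s)$ with $t<s$ land in the same one. Then $(p_s|\rho_t)_x>C$, a contradiction.
\end{proof}

We say that a finite singular set is blocking if its span is. Theorem~\ref{thm:dichotomy} will mostly be used in the following form:
\begin{equation}\label{eq:test}
\text{if $A$ is singular and $A^\perp$ misses some blocking set, then $\spn A$ is blocking.}
\end{equation}

\begin{cor}\label{cor:gp}
Any finite union of small subspaces is avoided by some point.
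\end{cor}

\begin{proof}
Induct on the number of subspaces $K_1,\dots,K_j$, the case $j=1$ being Theorem~\ref{thm:dichotomy}. Take an extreme $q$ avoiding the first $j-1$ of them, any extreme $p$, and $g_i$ as in Lemma~\ref{lem:contraction}, with $g_iK_j\to K$. Then $K$ is small, so the points avoiding it form a nonempty open set. By Lemma~\ref{lem:gp}, this set contains a point $r$ opposite to $p$. For large $i$, the point $g_i^{-1}r$ avoids all of $K_1,\dots,K_j$.
\end{proof}

\begin{cor}\label{cor:maximal}
If $G$ has no strongly contracting element, then every maximal subspace is blocking.
\end{cor}

\begin{proof}
A maximal subspace $L$ satisfies $L^\perp=L$. Suppose that $\eta$ avoids $L$. By Lemma~\ref{lem:straight}(5) with $Z=\eta^\perp$, some sequence $g_i\eta^\perp$ converges into a subspace $\spn{\eta'}$. This subspace is small, so some $r$ avoids it. Then $\{g_i\eta,r\}^\perp=\emptyset$ for large $i$, contrary to Proposition~\ref{prop:closing}.
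\end{proof}

\section{The Polar Space}\label{sec:polar}

From now until Section~\ref{sec:proofs}, we also assume that $G$ has no strongly contracting element. By Corollary~\ref{cor:maximal}, blocking subspaces exist. They have length at least two, so $n\ge2$.

In a top frame $\cF$, a singular subset $I$ is blocking if and only if $-I$ is. This follows from \eqref{eq:test}, since $\spn I\cap(-I)^\perp\subset\cF^\perp=\emptyset$. We use this and Lemma~\ref{lem:free}(1) without further comment.

\begin{prop}\label{prop:line}
Some blocking subspace has length two.
\end{prop}

\begin{proof}
Let $B$ be a blocking subspace of least length $k$, and let $K$ be a maximal proper subspace of $B$. Then $K$ is small. Fix a top frame $\cF$. By Corollary~\ref{cor:gp} and Lemma~\ref{lem:contraction}, after translating $B$ we may assume that every point of $K$ avoids every small subspace spanned by a subset of $\cF$.

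By Lemma~\ref{lem:free}(2), there is a singular $J\subset\cF$ with $|J|\le k$ and $B\cap J^\perp=\emptyset$. By \eqref{eq:test}, $J$ is blocking. So $|J|=k$ and the proper subsets of $J$ are small. For $v\in J$, choose $f_v\in B\cap(J\setminus v)^\perp$, which is necessarily opposite to $v$. Comparing lengths, we see that the $f_v$ span $B$, that $B\cap(J\setminus v)^\perp$ has length one, and that $\spn J\cap B^\perp=\emptyset$.

Choose $t\in K$ and $a\in\spn J\cap K^\perp$. Then $B\cap a^\perp=K$ by maximality. For each $v\in J$,
\[B\cap\{a,v\}^\perp=K\cap v^\perp=\emptyset,\qquad \spn J\cap\{t,-v\}^\perp=\spn{J\setminus v}\cap t^\perp=\emptyset.\]

If $k<n$, also choose a vertex $w\notin\pm J$. It is opposite to $t$, and hence to $f_{v}$ for some $v\in J$. Then $I=(J\setminus v)\cup\{w\}$ satisfies $B\cap I^\perp=\emptyset$, so $I$ is blocking.

Now take limits along a straight sequence $(x_i)$ toward $\spn J$. The limit $\cF'$ is a top frame. For singular $A\subset\cF$ the limit of $\spn A$ lies in $\spn{A'}$. So $a'\in\spn{J'}$, and $I'$ is blocking when $k<n$. We have $t(x_i)\to\infty$ by Lemma~\ref{lem:straight}(4), while every vertex outside $J$ is bounded below on $(x_i)$. Hence $t'\in\spn{-J'}$. By Lemma~\ref{lem:straight}(2) and compactness, the two displayed intersections remain empty when $B$ and $\spn J$ are replaced by their limits, which are blocking sets. By \eqref{eq:test}, $\spn{a',v'}$ and $\spn{t',-v'}$ are blocking, so they have length at least $k$. Dropping the primes, we have a top frame and collinear points $a$ and $t$ with
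\[\spn{a,u}=\spn J\quad\text{and}\quad\spn{t,-u}=\spn{-J}\qquad\text{for all } u\in J.\]

\emph{Case 1: $k<n$.} A point of $\spn{-I}\cap\{a,w\}^\perp$ is collinear with $v$ and $a$, and hence with $J$. So it lies in $\cF^\perp$, which is empty. By \eqref{eq:test}, $\spn{a,w}$ is blocking. A point of $\spn{a,w}\cap\{-v,-w\}^\perp$ is collinear with $t$, because $t\perp a$ and $t\perp w$. It is therefore collinear with $-J$, and again lies in $\cF^\perp$. By \eqref{eq:test}, $\spn{-v,-w}$ is blocking, and it has length two.

\emph{Case 2: $k=n$.} Choose distinct $u,v\in J$. Then $\{a,t,u,-v\}^\perp=\cF^\perp=\emptyset$. A maximal subspace containing $u$ and $-v$ is blocking and misses $\{a,t\}^\perp$. So $\spn{a,t}$ is blocking. It misses $\{u,-v\}^\perp$, so $\spn{u,-v}$ is blocking, and it has length two.
\end{proof}

\begin{prop}\label{prop:pairs}
In a top frame, every pair of distinct collinear vertices is blocking.
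\end{prop}

\begin{proof}
Let $x,y,z$ be vertices from three different pairs of a top frame $\cF$. We first show that if $\{x,z\}$ and $\{y,z\}$ are blocking, then so is $\{x,y\}$.

Take $r$ opposite to $x$ and $z$, and take $t\in\spn{x,z}\cap r^\perp$. Then $t$ lies in neither $\spn x$ nor $\spn z$, so it is opposite to $-z$ and to $-x$. Since $\spn{-y,-z}\cap y^\perp=\spn{-z}$, the blocking subspace $\spn{-y,-z}$ misses $\{t,y\}^\perp$. So $\spn{t,y}$ is blocking. Choose $t^*\in\spn{-x,-z}\cap t^\perp$. It is collinear with $\spn{t,y}$. It does not lie in $\spn{-x}$, so it is opposite to $z$. Thus $\spn{t,y}$ misses $\spn z$. But $\spn{t,y}\cap\{-x,-y\}^\perp\subset\spn z$. By \eqref{eq:test}, $\{-x,-y\}$ is blocking, and hence so is $\{x,y\}$.

Now let $\ell$ be a blocking subspace of length two. By Lemma~\ref{lem:gp} and minimality, after a translation $\ell$ contains a point avoiding $\cF$. The \emph{trace} $\ell\cap v^\perp$ of each vertex $v$ then has length one, so any two traces are equal or disjoint. They are not all equal, as $\cF^\perp=\emptyset$. By \eqref{eq:test}, collinear vertices with different traces form a blocking pair.

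Suppose that a pair $\{x,y\}$ is small. Then $n\ge3$ by Corollary~\ref{cor:maximal}, and $x$ and $y$ have the same trace. By the first part of the proof, every vertex $z\notin\{\pm x,\pm y\}$ has this trace too. The same applies to the small pair $\{-x,-y\}$. So all traces are equal, a contradiction.
\end{proof}

\begin{prop}\label{prop:extreme}
Every point of $M$ is extreme, and every subspace of length at least two is blocking.
\end{prop}

\begin{proof}
In a flag of length $n$, every pair $\{p_j,p_l\}$ is blocking. Otherwise it is small, and Lemma~\ref{lem:straighten} gives a top frame with a small pair.

Suppose that the first $j$ terms of a flag of length $n$ form a frame. We show by induction on $j$ that $S=\spn{p_1,\dots,p_j}$ is $(j-1)$-blocking. Let $j\geq2$ and $r\in M$. If $r\perp S$, then $S\cap r^\perp$ contains $\spn{p_1,\dots,p_{j-1}}$, which is $(j-2)$-blocking. Otherwise, reorder the frame so that $r$ is opposite to $p_1$. For $2\le l\le j$, choose $t_l\in\spn{p_1,p_l}\cap r^\perp$. The subspace $\spn{p_1,p_l}$ has length two, since a longer flag in it could be continued to a flag of length $n+1$. So $\spn{p_1,p_l}\cap q_l^\perp=\spn{p_1}$ has length one, and $t_l$ is opposite to $q_l$. The pairs $(t_l,q_l)$ form a frame of size $j-1$. Following it by $(p_1,r)$ and the last $n-j$ terms gives a flag of length $n$. By induction, $S\cap r^\perp$ is $(j-2)$-blocking, as required.

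Thus some subspace is $(n-1)$-blocking. By minimality, every $p\in M$ lies in a limit of it, and so in an $(n-1)$-blocking subspace $S$. Cut $S$ down to $\spn p$ by hyperplanes, each making the subspace strictly smaller. At least $n-1$ hyperplanes are needed, because $\spn p$ is not blocking. As $S$ has length at most $n$, the length of $\spn p$ is one.

Finally, let a subspace $S$ contain a flag $(p_1,q_1),(p_2,q_2)$, and suppose that $\eta$ avoids $S$. Take limits along a straight sequence toward $S$. By Lemma~\ref{lem:straight}, $q_1'$ and $q_2'$ lie in $\spn{\eta'}$, and $p_1'$ is opposite to $q_1'$ but collinear with $q_2'$. So $\eta'$ is not extreme, a contradiction.
\end{proof}

\begin{lem}\label{lem:two}
If $x,y\in M$ are collinear, then $\spn{x,y}$ has length at most two.
\end{lem}

\begin{proof}
Otherwise, the points of some flag of length three form a set $I$ such that $I^\perp$ meets every $2$-blocking set. This property passes to limits. By Lemma~\ref{lem:maxframe}, we may assume that $I$ lies in a frame and that $\spn{-I}\cap I^\perp=\emptyset$.

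Let $r\in M$. By Proposition~\ref{prop:extreme}, for each $v\in I$ the subspace $\spn{-(I\setminus v)}$ contains a point of $r^\perp$, and this point is collinear with $v$. These three points are not all equivalent, since they would then lie in $I^\perp$. So $\spn{-I}\cap r^\perp$ has length at least two and is blocking. Thus $\spn{-I}$ is $2$-blocking but misses $I^\perp$, a contradiction.
\end{proof}

Let $Q=M/{\sim}$. The \emph{lines} of $Q$ are the images of the subspaces of length two.

\begin{thm}\label{thm:polar}
$Q$ is a nondegenerate polar space of rank $n$, each of whose lines is infinite.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:extreme} and Lemma~\ref{lem:two}, two distinct points of $Q$ are collinear exactly when they lie on a line, and then they span it. Each point is collinear with at least one point of each line, and so with one or all of them. No point is collinear with all points. Given finitely many points of a line, Lemma~\ref{lem:gp} gives a hyperplane containing none of them, and this hyperplane meets the line. So lines are infinite.

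Let $\Sigma_1\subsetneq\dots\subsetneq\Sigma_k$ be nonempty singular subsets of $Q$, each containing the line through any two of its points. Take $p\in\Sigma_1$ and $r$ opposite to $p$. Each $\Sigma_j$ with $j\geq2$ is the union of the lines joining $p$ to $\Sigma_j\cap r^\perp$. So these intersections form a chain of $k-1$ such sets, in a subspace shorter than $\spn{\Sigma_k}$. By induction $k\le n$, and top frames show that $k=n$ occurs.

We have verified the axioms of Buekenhout and Shult: every point is collinear with one or all points of every line, no point is collinear with all others, lines have at least three points, and the rank is finite. By \cite{BSh}, $Q$ is a polar space in the sense of Veldkamp and Tits.
\end{proof}

\section{The Rank Rigidity Theorem}\label{sec:main}

We use the standard theory of polar spaces \cite[Chapter~7]{Ti}. The singular subspaces of $Q$ are the images of our subspaces. A subspace of length $j$ is spanned by $j$ points, is $(j-1)$-blocking, and misses $S^\perp$ for some subspace $S$ of the same length.

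There are two possibilities. Either the subspaces are the vertices of a thick building of type $C_n$, or every subspace of length $n-1$ lies in exactly two maximal ones. In the second case, $Q$ is a grid if $n=2$, and its oriflamme complex is a thick building of type $D_n$ if $n\ge3$. A \emph{grid} is a product $\mathbb A\times\mathbb B$ in which two points are collinear exactly when they share a coordinate.

\subsection{Grids}

\begin{prop}\label{prop:grid}
$Q$ is not a grid.
\end{prop}

\begin{proof}
Suppose that it is. We show that $X$ is quasi-isometric to a product, contrary to Convention~\ref{conv}. Below, $O(1)$ denotes a quantity bounded in terms of $X$ and $M$ alone.

We claim that $(s|s^*)_x=(p|p^*)_x+O(1)$ for every frame $(p,p^*),(s,s^*)$ and every $x\in X$. If not, take a sequence of frames and points with $(s|s^*)_x-(p|p^*)_x\to\infty$. By Lemma~\ref{lem:helly}, we can move $x$ by at most $(p|p^*)_x+\delta$ to arrange that $(p|p^*)_x\le\delta$. Then $R=(s|s^*)_x\to\infty$. Apply Lemma~\ref{lem:helly} to
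\[s-s(x)+R,\quad s^*-s^*(x)+R,\quad p-p(x),\quad p^*-p^*(x),\quad d(\cdot,x)-R.\]
At the resulting point $y$, the products $(p|p^*)_y$, $(s|s^*)_y$, $(s|x)_y$ and $(s^*|x)_y$ are bounded, while $(p|x)_y$ and $(p^*|x)_y$ tend to infinity. Translate $y$ to $o$ and pass to a limit. We obtain a frame, denoted by the same letters, and a horofunction $\xi$ that is collinear with $p$ and $p^*$ and opposite to $s$ and $s^*$.

By Lemma~\ref{lem:comp}, there are $z,z^*\preceq\xi$ in $M$, opposite to $s$ and $s^*$ respectively. They are collinear with each other and lie in $\{p,p^*\}^\perp$. In a grid this forces $z\sim s^*$ and $z^*\sim s$. But $s$ and $s^*$ are opposite. The claim follows.

Choose a representative $p_{ab}\in M$ of each $(a,b)\in\mathbb A\times\mathbb B$, and put $\beta_{ab}(x,y)=p_{ab}(x)-p_{ab}(y)$. By the claim and \eqref{eq:base},
\begin{equation}\label{eq:rect}
\beta_{ab}+\beta_{a^*b^*}=\beta_{ab^*}+\beta_{a^*b}+O(1).
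\end{equation}
This holds for any representatives, so changing a representative changes $\beta_{ab}$ by $O(1)$. Fix $(a_0,b_0)$. Let $d_1(x,y)$ be the oscillation of $a\mapsto\beta_{ab_0}(x,y)$, and let $d_2(x,y)$ be the oscillation of $b\mapsto\beta_{a_0b}(x,y)$. These are pseudometrics. By \eqref{eq:rect}, they depend on $(a_0,b_0)$ only up to $O(1)$, and with \eqref{eq:ext} we get
\[d_1+d_2=2d+O(1).\]
Both are unbounded. Indeed, by Lemma~\ref{lem:helly} we can lower two collinear vertices of a frame simultaneously by any amount, which raises the other two.

It remains to find, given $x$ and $y$, a point $z$ with $d_2(x,z)=O(1)$ and $d_1(z,y)=O(1)$. By \eqref{eq:ext}, choose $(a,b)$ with $\beta_{ab}(x,y)=d(x,y)+O(1)$, and then $(a^*,b^*)$ with $(p_{ab}|p_{a^*b^*})_x=O(1)$. Write $d(x,y)=t+t^*$ and $\beta_{ab^*}(x,y)=t-t^*$, with $t,t^*\geq0$. By Lemma~\ref{lem:helly}, there is $z$ with
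\[d(x,z)\le t+\delta,\qquad d(z,y)\le t^*+\delta,\qquad\beta_{ab^*}(x,z)\ge t-\delta.\]
Up to $O(1)$, we have $\beta_{ab}(x,z)=\beta_{ab^*}(x,z)=t$ and $\beta_{a^*b^*}(x,z)=-t$. So $d_1(x,z)\ge2t+O(1)$, which gives $d_2(x,z)=O(1)$. Up to $O(1)$, we also have $\beta_{ab}(z,y)=t^*$ and $\beta_{ab^*}(z,y)=-t^*$. So $d_2(z,y)\ge2t^*+O(1)$, which gives $d_1(z,y)=O(1)$.
\end{proof}

\subsection{The compact building}

Let $\Delta$ be the thick irreducible building associated with $Q$. A spherical building is \emph{compact} if the vertices of each type form a compact Hausdorff space and the chambers form a closed subset of the product of these spaces \cite{BSp1}.

\begin{prop}\label{prop:compact}
$\Delta$ is a compact building, and $G$ acts on it by homeomorphisms.
\end{prop}

\begin{proof}
If $p_i\sim q_i$ converge to $p$ and $q$, then $\{p,q\}$ is small. So $p\sim q$ by Proposition~\ref{prop:extreme}. Thus $\sim$ is closed, and $Q$ is compact and metrizable. Give the subspaces the Hausdorff topology as closed subsets of $Q$.

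Let subspaces $S_i$ of length $j$ converge to $Z$ in $M$. Then $Z$ is singular and $(j-1)$-blocking, and $Z^\perp$ meets every $j$-blocking set. The first two facts show that $\spn Z$ has length at least $j$, and the last that it has length at most $j$. Each point of $\spn Z$ is cut out of it by $j-1$ hyperplanes, so $Z$ and $\spn Z$ have the same image in $Q$. Hence the subspaces of length $j$ form a compact space. Inclusion is a closed relation.

In type $D_n$, the maximal subspaces disjoint from a given one form an open set and all belong to the same one of the two families. So each family is open and closed. Two maximal subspaces are incident when they are distinct and contain a common subspace of length $n-1$, and this is a closed relation between the two families.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $G$ is virtually cyclic, then any element of infinite order has a coarsely dense orbit and so is strongly contracting. Hence, if (1) and (2) fail, all our standing assumptions hold. Then (3) follows from Theorem~\ref{thm:polar} and Propositions~\ref{prop:grid} and~\ref{prop:compact}.
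\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Since $n\ge3$, the building $\Delta$ is Moufang, by a theorem of Tits. An infinite irreducible compact Moufang building is, as a topological building, the boundary of an irreducible symmetric space of noncompact type or of a locally finite Bruhat--Tits building $Y$ \cite[Theorem~1.2 and Propositions~6.3--6.4]{GKVW}. Every automorphism of $\partial Y$ that is a homeomorphism is induced by a unique isometry of $Y$; see \cite[Addendum~1.3]{Le} and \cite[Section~7]{CLS2}. So $G$ acts on $Y$ by isometries. Fix $y\in Y$.

Suppose that the action is not proper. Then a sequence of distinct elements $g_i$ converges to an isometry $\phi$ of $Y$. We may assume that $g_io\to\alpha$ and $g_i^{-1}o\to\beta$ in $\partial X$. By Lemmas~\ref{lem:comp} and~\ref{lem:gp}, there are opposite points $p,q\in M$ that are both opposite to $\beta$. By Lemma~\ref{lem:dyn}(2), all accumulation points of $g_ip$ and $g_iq$ are $\preceq\alpha$, and so are collinear. Thus $\phi$ does not preserve opposition, a contradiction.

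Suppose that the action is not cocompact. Then the Dirichlet domain at $y$ contains a ray from $y$, to a point $\xi\in\partial Y$ say. Its Busemann function satisfies $b_\xi(gy)\ge b_\xi(y)$ for all $g\in G$. Let $c$ be a chamber containing $\xi$, given by a chain of subspaces $S_1\subset\dots\subset S_n$. Take a straight sequence $(x_i)$ toward $S_n$, with $g_ix_i=o$. Pass to a subsequence with $g_iy\to a$, $g_i^{-1}y\to b$ and $g_i\xi\to\xi'$ in $\partial Y$. We have $b_{g_i\xi}(g_iy)\le b_{g_i\xi}(y)$. By convexity, $b_{\xi'}$ is bounded above on the ray from $y$ to $a$. So the Tits distance from $\xi'$ to $a$ is at most $\pi/2$.

Choose a chamber $c^*$ opposite both to $c$ and to a chamber containing $b$ \cite[Proposition~3.30]{Ti}. The chambers $c$ and $c^*$ are spanned by the two halves of a top frame, one of which spans $S_n$. By Lemma~\ref{lem:straight}(3), along a subsequence $g_ic$ and $g_ic^*$ converge to opposite chambers. The first contains $\xi'$. The chamber $c^*$ contains an antipode $\zeta$ of $b$, and $g_i\zeta\to a$ by $\pi$-convergence \cite{PS}. So the second contains $a$. Chambers of an irreducible spherical building have diameter less than $\pi/2$. Hence the distance from $\xi'$ to $a$ exceeds $\pi/2$, a contradiction.
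\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Quadric groups are Helly, and so act properly and cocompactly on injective spaces \cite{CCGHO}. Strongly contracting elements are Morse. By Theorem~\ref{thm:A}, it remains to exclude the situation of Theorem~\ref{thm:B}. There $G$ acts properly and cocompactly on a symmetric space or Euclidean building of rank at least three. Such a group contains $\Z^3$, by \cite{PR} in the first case and \cite[Theorem~8.9]{BB} in the second. But by the Quadric Flat Torus Theorem \cite[Theorem~A]{HM}, $\Z^3$ cannot act metrically properly on a quadric complex.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} W. Ballmann, \emph{Nonpositively curved manifolds of higher rank}, Ann. of Math. \textbf{122} (1985), 597--609.

\bibitem{BB} W. Ballmann and M. Brin, \emph{Orbihedra of nonpositive curvature}, Publ. Math. IH\'ES \textbf{82} (1995), 169--209.

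\bibitem{BSh} F. Buekenhout and E. Shult, \emph{On the foundations of polar geometry}, Geom. Dedicata \textbf{3} (1974), 155--170.

\bibitem{BSp1} K. Burns and R. Spatzier, \emph{On topological Tits buildings and their classification}, Publ. Math. IH\'ES \textbf{65} (1987), 5--34.

\bibitem{BSp2} K. Burns and R. Spatzier, \emph{Manifolds of nonpositive curvature and their buildings}, Publ. Math. IH\'ES \textbf{65} (1987), 35--59.

\bibitem{CS} P.-E. Caprace and M. Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. \textbf{21} (2011), 851--891.

\bibitem{CLS1} N. Cavallucci, A. Lytchak and S. Stadler, \emph{Rank rigidity for Hadamard spaces}, arXiv:2612.31289.

\bibitem{CLS2} N. Cavallucci, A. Lytchak and S. Stadler, \emph{Rank rigidity at infinity}, arXiv:2612.35211.

\bibitem{CCGHO} J. Chalopin, V. Chepoi, A. Genevois, H. Hirai and D. Osajda, \emph{Helly groups}, Geom. Topol. \textbf{29} (2025), 1--70.

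\bibitem{DSZ} C. Dru\c{t}u, D. Spriano and S. Zbinden, \emph{Weak rank rigidity for groups with a navigable path system}, arXiv:2605.29837.

\bibitem{GKVW} T. Grundh\"ofer, L. Kramer, H. Van Maldeghem and R. M. Weiss, \emph{Compact totally disconnected Moufang buildings}, Tohoku Math. J. \textbf{64} (2012), 333--360.

\bibitem{GS} D. Guralnik and E. Swenson, \emph{A `transversal' for minimal invariant sets in the boundary of a CAT(0) group}, Trans. Amer. Math. Soc. \textbf{365} (2013), 3069--3095.

\bibitem{HHP} T. Haettel, N. Hoda and H. Petyt, \emph{Coarse injectivity, hierarchical hyperbolicity, and semihyperbolicity}, Geom. Topol. \textbf{27} (2023), 1587--1633.

\bibitem{HM} N. Hoda and Z. Munro, \emph{The quadric flat torus theorem}, arXiv:2410.09905.

\bibitem{HO} J. Huang and D. Osajda, \emph{Helly meets Garside and Artin}, Invent. Math. \textbf{225} (2021), 395--426.

\bibitem{La} U. Lang, \emph{Injective hulls of certain discrete metric spaces and groups}, J. Topol. Anal. \textbf{5} (2013), 297--331.

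\bibitem{Le} B. Leeb, \emph{A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry}, Bonner Math. Schriften \textbf{326}, 2000.

\bibitem{Ly} A. Lytchak, \emph{Rigidity of spherical buildings and joins}, Geom. Funct. Anal. \textbf{15} (2005), 720--752.

\bibitem{PS} P. Papasoglu and E. Swenson, \emph{Boundaries and JSJ decompositions of CAT(0)-groups}, Geom. Funct. Anal. \textbf{19} (2009), 558--590.

\bibitem{PR} G. Prasad and M. S. Raghunathan, \emph{Cartan subgroups and lattices in semi-simple groups}, Ann. of Math. \textbf{96} (1972), 296--317.

\bibitem{Ru} K. Ruane, \emph{Dynamics of the action of a CAT(0) group on the boundary}, Geom. Dedicata \textbf{84} (2001), 81--99.

\bibitem{SZ} A. Sisto and A. Zalloum, \emph{Morse subsets of injective spaces are strongly contracting}, arXiv:2208.13859.

\bibitem{Ti} J. Tits, \emph{Buildings of spherical type and finite BN-pairs}, Lecture Notes in Math. \textbf{386}, Springer, 1974.

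\end{thebibliography}

\end{document}
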